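# Branching laws for cohomological representations of SO(p,q)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the multiplicity of symmetry breaking operators from SO(p,q) to SO(p−1,q) for representations cohomologically induced from finite-dimensional ones, in every real rank and for every relative position of the two infinitesimal characters. This covers all pairs of irreducible unitary representations with nonzero (𝔤,K)-cohomology, with arbitrary coefficients. In real rank one we determine the multiplicity for all pairs of irreducible representations.

## 1. Introduction

Let $V=W\oplus\mathbb Re$ be a nondegenerate real quadratic space, with $e$ positive and $\dim W\ge2$. Put $G=SO(V)$ and $G'=SO(W)$. All representations are Casselman–Wallach. For irreducible $\Pi$ and $\pi$, the multiplicity
$$m(\Pi,\pi)=\dim\operatorname{Hom}_{G'}(\Pi,\pi)$$
is at most one [SZ]. The problem posed at the start of Kobayashi and Speh's monograph [KS] is to decide when it is nonzero.

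### 1.1. Previous results

* For tempered and generic parameters the answer is the Gross–Prasad conjecture [GP], proved over $\mathbb R$ by Luo, Chen–Luo and Chen [L, CL, C].
* For $(O(n+1,1),O(n,1))$ and trivial infinitesimal character it is [KS, Theorems 4.1, 4.2]. An extension is conjectured in [KS, Conjecture 13.15], and a rank one criterion for regular integral infinitesimal characters is stated in [KS2].
* In higher rank, special nontempered families attached to symmetric spaces are treated in [K1, ØS]. Multiplicities are also known to be stable under translations that avoid certain "fences" [KS3, K2], which does not determine their values.
* Gan, Gross and Prasad [GGP] have conjectures for Arthur packets. Parts of them are proved for $p$-adic orthogonal and unitary groups in [CCW].

### 1.2. Notation

Write $\mathrm x$ for the identity character of $\mathbb R^\times$, and $\times,\rtimes$ for normalized parabolic induction. We identify representations of $SO(V)$ that are conjugate under $O(V)$; this does not affect multiplicities.

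Consider an infinitesimal character $\lambda_1>\lambda_2>\dots\ge0$ with $\lambda_i\in\mathbb Z+\frac12\dim V$. We call the $\lambda_i$ *letters*. An irreducible representation with this infinitesimal character is the Langlands quotient of a standard module $D_1\times\dots\times D_h\rtimes\sigma$, with $\sigma$ in the discrete series. Its letters are distributed among three kinds of *objects*, each having an interval.

* A *compact letter* $c$ is an entry of the Harish-Chandra parameter of $\sigma$. Its *sign* is $+$ or $-$ according as it belongs to the positive or the negative definite factor of the maximal compact subgroup. Its interval is $\{c\}$.
* A *real arc* is a factor $D_i=\operatorname{sgn}^\epsilon|\mathrm x|^a$. Its letter is $a$ and its interval is $[-a,a]$.
* A *complex arc* is a factor $D_i=D[b,a]$ with $|b|<a$: the essentially square-integrable representation of $GL_2(\mathbb R)$ with infinitesimal character $(a,-b)$. Its letters are $a,|b|$ and its interval is $[b,a]$.

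The words "contains", "maximal" and "longer" refer to intervals. The $D_i$ are ordered by decreasing length.

Let $\mathfrak q$ be a $\theta$-stable parabolic subalgebra with Levi subgroup
$$L=U(p_1,q_1)\times\dots\times U(p_r,q_r)\times SO(p_0,q_0).$$
The factors, in this order, cut the letters into consecutive *blocks*. Let $F$ be an irreducible finite-dimensional representation of $L$ with highest weight $\lambda-\rho$. The cohomologically induced representation $A_{\mathfrak q}(F)$ is irreducible, with infinitesimal character $\lambda$.

Let $\mathcal A$ be the class of these representations. It contains every irreducible unitary representation whose infinitesimal character is that of an algebraic finite-dimensional representation. For those, $F$ can be taken to be a unitary character [VZ, SR].

The objects of $A_{\mathfrak q}(F)$ are as follows [VZ, Theorem 6.16; KV, Chapter XI]. Consider a block $y_1>\dots>y_n$ of signature $(p_i,q_i)$ and put $h=\min(p_i,q_i)$.

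* A unitary block has the nested arcs $D[y_{n+1-j},y_j]$ for $j\le h$.
* The orthogonal block has real arcs $D_1,\dots,D_h$ with letters $y_1,\dots,y_h$. The sign character of $D_1$ is arbitrary, and
$$D_j/D_{j+1}=\mathrm x^{\,y_j-y_{j+1}-1}|\mathrm x|.\tag{1}$$
* The remaining letters of each block are compact, with the sign of $p_i-q_i$.

### 1.3. Results

Let $\Pi,\pi\in\mathcal A$ have letters $\lambda_i$ and $\nu_j$. One list consists of integers and the other of half-integers. For objects $E,D$ on opposite sides, write $E\prec D$ if $D$ contains $E$ and, when both are real arcs, $D/E=\mathrm x^d|\mathrm x|^{1/2}$ for some $d\in\mathbb N=\{0,1,\dots\}$.

An arc $D$ of $\Pi$ is *supported* in the following cases.

1. $D$ contains other arcs of $\Pi$, the largest being $D'$, and $\pi$ has an arc $E$ with $D'\prec E\prec D$.
2. $D$ contains no other arc of $\Pi$, and for each letter $y$ of $D$, some object $E\prec D$ of $\pi$ has a letter between $y$ and $y^*$. Here $y^*$ is the point of $\{\pm\lambda_i\}\setminus\{y\}$ in the interval of $D$ that is nearest to $y$.
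3. $\dim V$ is even and $D$ is a real arc whose letter is the smallest letter of $\Pi$.

Support of arcs of $\pi$ is defined symmetrically. The *charge* of a compact letter is its sign if it belongs to $\Pi$, and the opposite sign if it belongs to $\pi$.

**Theorem A.** *For $\Pi,\pi\in\mathcal A$, we have $m(\Pi,\pi)=1$ if and only if:*

* **(A)** *the compact letters of $\Pi$ and $\pi$, merged in decreasing order, have charges $+,-,+,-,\dots$;*
* **(S)** *every arc of $\Pi$ and of $\pi$ is supported.*

In the cases relevant to cohomology, this becomes a condition on Levi subgroups.

**Theorem B.** *Let $\Pi,\pi\in\mathcal A$. Suppose that both are unitary, or that $\lambda_1>\nu_1>\lambda_2>\nu_2>\cdots$. Then $m(\Pi,\pi)=1$ if and only if one can write $\Pi=A_{\mathfrak q}(F)$ and $\pi=A_{\mathfrak q'}(F')$ with*
$$L=\prod_{i=1}^rU(p_i,q_i)\times SO(p_0,q_0),\qquad L'=\prod_{i=1}^rU(p_i',q_i')\times SO(p_0',q_0'),$$
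*factors $U(0,0)$ being allowed, so that:*

* (a) *$p_i+q_i$ and $p_i'+q_i'$ differ by one for all $i\ge0$, and $(p_i-q_i)-(p_i'-q_i')=(-1)^{i-1}$ for $i\ge1$;*
* (b) *the letters of each pair of corresponding factors interlace, starting with the larger factor, and lie above those of the later pairs;*
* (c) *if both sides have real arcs, the largest real arcs of the two sides are related by $\prec$.*

When $\lambda$ and $\nu$ interlace, for example for trivial infinitesimal characters, (a) and (b) say simply
$$q_i'=q_i,\qquad p_i'=p_i+(-1)^i\qquad(1\le i\le r).$$
For unitary representations, (a) and (b) match Arthur $SL_2$-blocks whose sizes differ by one, as in the relevance condition of [GGP].

Now let $(G,G')=(SO(n+1,1),SO(n,1))$. An arbitrary irreducible $\Pi$ is either a discrete series representation $\sigma$, or the irreducible quotient of $\chi\rtimes\sigma$. In the second case $\sigma$ is an irreducible representation of $SO(n)$ and $\chi=\operatorname{sgn}^\epsilon|\mathrm x|^s$ with $\operatorname{Re}s\ge0$. Let $v_1>v_2>\dots\ge0$ be the letters of $\sigma$. Define $\chi',\sigma',t,w_j$ in the same way for $\pi$.

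**Theorem C.** *For all irreducible $\Pi$ of $SO(n+1,1)$ and $\pi$ of $SO(n,1)$, we have $m(\Pi,\pi)=1$ if and only if:*

* (i) *$v_1>w_1>v_2>w_2>\cdots$;*
* (ii) *if $\chi\rtimes\sigma$ is reducible, then the interval $(s^*,s)$ contains some $w_j$, or it contains $t$ and $\chi/\chi'=\mathrm x^d|\mathrm x|^{1/2}$ with $d\in\mathbb N$; here $s^*$ is the largest $v_i<s$, or $-s$ if there is none;*
* (iii) *condition (ii) holds with the two sides exchanged.*

We also deduce [KS, Conjecture 13.15]. We make no claim about higher rank representations outside $\mathcal A$.

The proof starts from the fact that two standard modules carry at most one invariant form. We decide whether that form descends to the Langlands quotients one arc at a time. Translation lets us make the arc under study the longest, and then orbit analysis applies to it.

## 2. Results used

Let $B(\Pi,\pi)$ be the space of continuous $G'$-invariant bilinear forms on $\Pi\times\pi$. It is finite-dimensional [KO]. For irreducible representations its dimension is $m(\Pi,\pi)$, by [KS, Theorem 5.4] and because $\pi^\vee$ is $O(W)$-conjugate to $\pi$.

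Let $D$ be a character of $GL_1$ or an essentially square-integrable representation of $GL_2$. Define $e(D)\in\mathbb R$ by requiring $D|\det|^{-e(D)}$ to be unitary. For an arc, this is half its length. For $\pi$ of finite length, let $t(\pi)$ be the largest $e(D)$ in the Langlands data of its composition factors, or $0$ if there is none. For a standard module, $t(\pi)=e(D_1)$.

Let $P_j$ be the stabilizer of an isotropic $j$-plane in $SO(W)$, or of a $j$-plane in $GL_k$. A *$j$-exponent* is a number $c$ such that $z^c$ is an eigenvalue of the central element $z\in\mathbb R_{>0}\subset GL_j$ on the normalized Jacquet module along $P_j$.

**(F1) Exponents** [BW, Chapter IV; HS]. A $j$-exponent is a sum of $j$ coordinates of the infinitesimal character, with signs in the orthogonal case. For a representation $\pi$ of $SO(W)$ its real part is at least $-j\,t(\pi)$. For a subquotient of the representation $D_1\times\dots\times D_h$ of $GL_k$ its real part is at least $j\min e(D_i)$.

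**(F2) The longest arc.** Let $D$ be an arc of an irreducible $\Pi$ that is strictly longer than the others. Let $\Pi_1$ be the irreducible representation with the remaining objects. Then:

* $\Pi$ is a quotient of $D\rtimes\Pi_1$ and embeds in $D^\vee\rtimes\Pi_1$;
* no composition factor of the kernel of $D\rtimes\Pi_1\to\Pi$ has an arc with the same interval as $D$;
* if $D$ is real, $D^{-1}$ is the only character of $GL_1$ with exponent $-e(D)$ in the Jacquet module of $\Pi$.

These are the usual consequences of Langlands' lemma [BW, IV.4]: the intertwining integral converges and gives the leading asymptotic term of matrix coefficients.

**(F3) Cohomological induction and translation** [V, Chapters 7, 8; KV, Chapters VII, VIII, XI]. In the good range, cohomological induction is exact, preserves irreducibility, and takes standard modules to standard modules, block by block. Translation within a chamber is an equivalence that preserves standard modules and $\mathcal A$. The coherent family through $A_{\mathfrak q}(F)$ changes sign under reflections in simple roots of $L$, and vanishes on their walls.

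In particular, let $\Pi\in\mathcal A$ in (F2). Then $\Pi_1\in\mathcal A$. Expanding in standard modules shows that, in the Grothendieck group, $D\rtimes\Pi_1$ is cohomologically induced from the corresponding induced representation of $L$. So its composition factors have the same objects as $\Pi$ outside the block of $D$. If that block has real rank one, they have at most one arc in it, of the same kind as $D$.

**(F4) Nested arcs** [SV; V2]. If $D\supset D'$ are consecutive arcs of a block, then $D\times D'$ is reducible, and its Langlands quotient has no continuous Whittaker functional.

For a space of signature $(p,q)$, put $\operatorname{sig}=p-q$. A *spectator* is a character $|\mathrm x|^{iy}$ with $y$ real. All the numbers $y$ used are linearly independent over $\mathbb Q$ modulo the imaginary parts of the other parameters. Spectators commute with all other inducing factors, and inducing with them preserves irreducibility [SV].

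**(F5) The tempered Gross–Prasad theorem** [L, CL]. Let $\sigma,\sigma'$ be discrete series representations of $SO(V_0),SO(W_0)$, with $\operatorname{sig}V_0-\operatorname{sig}W_0=1$. Let $\eta,\eta'$ be products of spectators such that $\eta\rtimes\sigma$ and $\eta'\rtimes\sigma'$ belong to spaces whose dimensions differ by one. Then their multiplicity is $1$ if (A) holds and $0$ otherwise.

This is the root number recipe of [GP, §§10, 12] in our notation. Up to a constant, the distinguished character at a letter is $(-1)^k$, where $k$ counts the compact letters of the other side above it. Spectators do not contribute. For definite spaces, (A) is Weyl's interlacing law.

## 3. Translation

In §§3 and 4 the vector $e$ may have either sign, and all representations have infinitesimal characters. The method of this section comes from [KS3, K2]. We need it up to the fences and at the letter $0$.

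Let $e^*$ be the coordinate along $e$. For $z\in Z(\mathfrak g)$, the operator $v\mapsto(1\otimes e^*)(z\cdot(v\otimes e))$ is given by an element $\Phi(z)$ of $U(\mathfrak g)^{G'}=Z(\mathfrak g)\otimes Z(\mathfrak g')$ [Kn]. It therefore acts on $B(\Pi,\pi)$ by a scalar that is polynomial in the infinitesimal characters $\lambda,\nu$. Put
$$R(u)=r(u)\,\frac{\prod_j\big((u+\frac12)^2-\nu_j^2\big)}{\prod_i(u^2-\lambda_i^2)},\qquad r(u)=\begin{cases}u,&\dim V\text{ even},\\ (u+\frac12)^{-1},&\dim V\text{ odd}.\end{cases}$$
To the weights $\mu=\pm\varepsilon_i$ and $\mu=0$ of $V$ attach $u_\mu=\pm\lambda_i$ and $u_0=-\frac12$. Let $c_\mu(\lambda,\nu)$ be the residue of $R$ at $u_\mu$, regarded as a rational function of $(\lambda,\nu)$. Then the scalar is
$$\Phi(z)=\sum_\mu z(\lambda+\mu)\,c_\mu(\lambda,\nu).\tag{2}$$
For finite-dimensional representations this is the classical formula for squared reduced Wigner coefficients [Go]. It holds in general by Zariski density. Compare the universal scalar identity of [K2].

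**Lemma 1.** *Let $u=\pm\lambda_i$. Assume that $u$ and $u+1$ differ from $\pm\lambda_k$ for all $k\ne i$, and that $u\notin\{0,-\frac12,-1\}$ if $\dim V$ is odd. Let $T\Pi\subset\Pi\otimes V$ be the translation that replaces $u$ by $u+1$. Define $\kappa:\Pi\to T\Pi$ by projecting $v\otimes e$. If $u+\frac12\ne\pm\nu_j$ for all $j$, then $\kappa^*:B(T\Pi,\pi)\to B(\Pi,\pi)$ is bijective.*

*Proof.* Let $\mu$ be the weight with $u_\mu=u$. By the assumptions, $\lambda$ and $\lambda+\mu$ lie in the same facet for the integral roots, so $T$ is an equivalence. The projection is given by some $z\in Z(\mathfrak g)$ that equals $1$ at $\lambda+\mu$ and vanishes to high order at every other $\lambda+\mu'$.

By (2), $(1\otimes e^*)\circ\kappa$ acts on $B(\Pi,\pi)$ by $c_\mu(\lambda,\nu)$, which is finite and nonzero. So $\kappa^*$ is surjective. The inverse translation, with $-u-1$ in place of $u$, gives the opposite inequality of dimensions. ∎

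## 4. Induced representations

Proposition 2 and Lemma 3 are versions of the reduction of Mœglin–Waldspurger [MW] and Chen [C]. We prove them because we need reducible modules, nongeneric inducing data, and naturality.

Let $X=\langle x_1,\dots,x_k\rangle\subset V$ be isotropic, with $x_1,\dots,x_{k-1}\in W$ and $x_k\in e+W$. Assume that $V_1=X^\perp/X$ has dimension at least $2$. Let $N_j'$ be the unipotent radical of the stabilizer of $\langle x_1,\dots,x_j\rangle$ in $G'$. The stabilizer of $X$ in $G'$ is
$$H=(GL_{k-1}\times SO(V_1))\ltimes N'_{k-1}.$$
It acts on $X$ through the mirabolic subgroup of $GL_k$. Let $U\subset GL_k$ be the upper unitriangular group, $\psi$ a generic unitary character of $U$, and $H^\circ$ the inverse image of $U$ in $H$.

Let $\tau,\Pi_1,\pi$ be representations of $GL_k$, $SO(V_1)$, $G'$. Let $\operatorname{Wh}(\tau)$ be the finite-dimensional space of continuous $(U,\psi)$-functionals on $\tau$. Let $B^\circ(\Pi_1,\pi)$ be the space of continuous forms on $\Pi_1\times\pi$ that transform under $H^\circ$ by $\psi^{-1}$. For $k=1$, this is $B(\pi,\Pi_1)$ for the pair $SO(W)\supset SO(V_1)$.

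Call $\tau$ *resonant* with $\pi$ if, for some $1\le j\le k$, a $j$-exponent of $\tau$ and a $j$-exponent of $\pi$ have sum in $-\frac j2-\mathbb N$. For $k=1$ we require, more precisely, that $(\tau\,\mathrm x^d|\mathrm x|^{1/2})^{-1}$ occur in the Jacquet module of $\pi$ for some $d\in\mathbb N$.

**Proposition 2.** *There is a natural linear map*
$$B(\tau\rtimes\Pi_1,\pi)\longrightarrow\operatorname{Wh}(\tau)\otimes B^\circ(\Pi_1,\pi),\qquad\ell\mapsto\ell^\circ.$$
*It is injective if $\tau$ is not resonant with $\pi$.*

*Proof.* Put $n=\dim V$. The group $G'$ has at most two orbits on isotropic $k$-planes: the open orbit of $X$, and the closed orbit of planes in $W$. Restrict $\ell$ to sections compactly supported in the open orbit. Frobenius reciprocity gives an $H$-equivariant form $\beta_{k-1}(v,u,w)$ on $\tau\times\Pi_1\times\pi$.

Let $A_j\cong\mathbb R^j$ be the subgroup of $U$ given by column $j+1$. Put $U_j=A_{j+1}\cdots A_{k-1}$, and let $H_j\subset H$ be the inverse image of $GL_jA_jU_j$. By descending induction we construct forms $\beta_j$ such that:

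* $\beta_j$ is $(U_j,\psi)$-equivariant in $v$;
* under the diagonal action of $H_j$, it transforms by the character $|\det|^{(n+k-2j-3)/2}$ of $GL_j$.

For $j=k-1$, this character is the modulus $|\det|^{n-k-1}$ of $H$ divided by the normalizing factor $|\det|^{(n-k-1)/2}$ of the induction, as required.

Given $\beta_j$ with $j\ge1$, consider the functions $\phi(a)=\beta_j(\tau(a)v,u,w)$ on $A_j$. They have polynomial growth of bounded degree. Their Fourier transforms depend $GL_j$-equivariantly on the smooth vectors $v,u,w$. Since $GL_j$ is transitive on nontrivial characters of $A_j$, these transforms are smooth away from the origin. Let $\beta_{j-1}$ be the value at $\psi|_{A_j}$. It has both properties, because the Fourier transform raises the power of $|\det|$ by one. Put $\ell^\circ=\beta_0$.

Now suppose $\ell\ne0$ and $\ell^\circ=0$. We show that $\tau$ is resonant.

If $\beta_{k-1}=0$, then $\ell$ is supported on the closed orbit, with some finite transversal order $d$. The conormal space is the standard representation $\mathbb R^k$ of $GL_k$. The top symbol of $\ell$ is therefore a nonzero invariant pairing of $\pi$ with the representation of $G'$ induced from
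$$\big(\tau|\det|^{1/2}\otimes\operatorname{Sym}^d\mathbb R^k\big)\boxtimes\Pi_1 ,$$
where $\Pi_1$ is restricted to the orthogonal Levi factor in $G'$. Frobenius reciprocity gives a resonance with $j=k$, in the precise form required when $k=1$.

Otherwise $\beta_j\ne0=\beta_{j-1}$ for some $j\ge1$. The Fourier transforms are then supported at the origin, so the functions $\phi$ are polynomials. Let $d$ be the largest degree that occurs. The terms of degree $d$ are invariant in $v$ under $A_j$. They are also invariant under the first $j$ rows of $U_j$, on which $\psi$ is trivial. So they are invariant in $v$ under the unipotent radical of $P_j\subset GL_k$.

The group $N_j'\subset H_j$ acts on $X$ through that radical and acts trivially on $V_1$. Hence these terms are also $N_j'$-invariant in $w$. The action of the centre of $GL_j$ now gives $j$-exponents $c$ of $\tau$ and $c'$ of $\pi$ with
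$$c+c'+\tfrac{j(k-j)}2+\tfrac{j(n-j-2)}2=\tfrac{j(n+k-2j-3)}2-d .$$
That is, $c+c'=-\frac j2-d$. ∎

**Lemma 3.** *Let $k\le2$.*

1. *If $\tau$ is a product of spectators, then $B(\tau\rtimes\Pi_1,\pi)\cong B^\circ(\Pi_1,\pi)$.*
2. *If $\tau$ is a character of $GL_1$ or is essentially square-integrable, and $B^\circ(\Pi_1,\pi)\ne0$, then $B(\tau\rtimes\Pi_1,\pi)\ne0$.*

*Proof.* Let $\mathcal W$ span $\operatorname{Wh}(\tau)$ and put $\tau_s=\tau|\det|^s$. For $\beta\in B^\circ(\Pi_1,\pi)$ consider, as in [JSZ],
$$Z_s(f,w)=\int_{H^\circ\backslash G'}(\mathcal W\otimes\beta)\big(f(g),\pi(g)w\big)\,dg,\qquad f\in\tau_s\rtimes\Pi_1 .$$
Define Iwasawa coordinates by $t_1\cdots t_j=\|g^{-1}(x_1\wedge\dots\wedge x_j)\|^{-1}$. The coordinate $t_k$ is bounded, because $g^{-1}x_k\in e+W$ while $g^{-1}x_i\in W$ for $i<k$. Each coset has a representative whose norm is bounded by a power of $\max t_i^{\pm1}$.

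The integrand is thus bounded by $(t_1\cdots t_k)^{\operatorname{Re}s}$ times a fixed power of $\max t_i^{\pm1}$. For $k=2$, the Whittaker function also decays rapidly as $t_1/t_2\to\infty$. So $Z_s$ converges and is holomorphic for $\operatorname{Re}s\gg0$. The map $\beta\mapsto Z_s$ is injective: test it on sections supported in the open orbit, using for $k=2$ that the Kirillov model contains $C_c^\infty(\mathbb R^\times)$.

Fix a large even $N$. Raising the coordinates of $\tau_s$ one step at a time, the larger one first, gives $G'$-maps
$$\kappa_s:\tau_s\rtimes\Pi_1\to\tau_{s+N}\rtimes\Pi_1.$$
They are meromorphic in $s$, because the projections are given by central elements rational in $s$. By Lemma 1, $\kappa_s^*$ is bijective for all but finitely many $s$.

In case 1 this includes $s=0$, so $\dim B\ge\dim B^\circ$. Spectators are not resonant, by (F1), so Proposition 2 gives equality. In case 2, take the leading Laurent coefficient of $Z_{s+N}\circ\kappa_s$ at $s=0$. ∎

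If $E$ is an arc, the irreducible summands $E'$ of $E\otimes X$ are its *lengthenings*. A real arc has the single lengthening $E\,\mathrm x$. The lengthenings of $D[b,a]$ are $D[b,a+1]$ and $D[b-1,a]$, where $D[-a,a]$ means the limit of discrete series $|\mathrm x|^a\times\operatorname{sgn}|\mathrm x|^a$. Contraction with $e^*$ defines a $G'$-map
$$\gamma:E'\rtimes\Pi_1\subset(E\rtimes\Pi_1)\otimes V\longrightarrow E\rtimes\Pi_1 .$$

**Lemma 4.** *If $E$ is not resonant with $\pi$, then $\gamma^*$ is injective on $B(E\rtimes\Pi_1,\pi)$.*

*Proof.* On the open orbit, $\gamma$ is induced by the mirabolic-equivariant map $\gamma_0=(1\otimes e^*)|_{E'}:E'\to E$. Hence $(\gamma^*\ell)^\circ=(\gamma_0^*\otimes1)\ell^\circ$.

The map $\gamma_0$ is nonzero, since the $GL_k$-translates of $e^*|_X$ span $X^*$. By injectivity of the Kirillov model of $E$, we get $\mathcal W\circ\gamma_0\ne0$. Now apply Proposition 2. ∎

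## 5. Pairs of arbitrary dimensions

From now on a *pair* consists of representations of $SO(V)$ and $SO(W)$ with $\operatorname{sig}V-\operatorname{sig}W=1$, in any dimensions. Induce both with spectators until the dimensions are large and differ by one. Let $b(\Pi,\pi)$ be the dimension of the resulting space of invariant forms.

This number does not depend on the choices. By Lemma 3(1) with $k=1$, it is unchanged when a spectator is added on the smaller side. Since spectators commute, any two choices are connected by such steps and their inverses. In particular, **either side can be made the larger one**, so the results of §§3 and 4 apply to both sides.

Proposition 2 and Lemma 3 give the following for any $D$ as in Lemma 3(2):
$$b(\Pi_1,\pi)\ne0\ \Longrightarrow\ b(D\rtimes\Pi_1,\pi)\ne0,\tag{3}$$
$$b(D\rtimes\Pi_1,\pi)\le b(\Pi_1,\pi)\quad\text{if $D$ is not resonant with $\pi$.}\tag{4}$$
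By (F1), inequality (4) applies whenever $e(D)\ge t(\pi)$.

**Lemma 5.** *Let $I=D_1\times\dots\times D_h\rtimes\sigma$, with $\sigma$ in the discrete series, the $D_i$ as in Lemma 3(2), and $e(D_1)\ge\dots\ge e(D_h)\ge0$. Let $J$ be of the same form on the other side. Then $b(I,J)=1$ if the two discrete series satisfy (A), and $b(I,J)=0$ otherwise.*

*Proof.* Use (3) and (4) to remove a factor with the largest $e(D)$ on either side. Repeat, and finish with (F5). ∎

By Lemma 1, we may move the letters of both sides by integers, keeping them nonnegative and keeping their total order. This does not change $b$ for any subquotients of standard modules. A real arc is multiplied by a power of $\mathrm x$, so $\prec$, (A) and (S) are preserved. We therefore assume in the rest of this section and in §6 that **all letters are positive**.

**Lemma 6 (stretching).** *Let $E$ be a real arc, or a complex arc with positive endpoints. We can move the letters so that $E$ becomes longer than every arc that does not contain $E$.*

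*Proof.* Widening a gap of the merged list of letters by $N$ means adding $N$ to all letters above it. The mirror gap on the negative axis widens too. Take $N$ large.

If $E$ is real, widen the gap just below its letter by $N$. Then $E$ grows by $2N$, and an arc not containing $E$ grows by at most $N$.

If $E$ is complex, widen the gap just inside its upper end by $2N$, and the gap just inside its lower end by $N$. Then $E$ grows by $3N$. An arc not containing $E$ covers at most the first gap, or at most the second gap and its mirror. So it grows by at most $2N$. ∎

The next lemma is the orthogonal analogue of the vanishing theorem in [KS3]. It does not need the letters to be positive.

**Lemma 7.** *Let $\Pi\in\mathcal A$ and let $\pi$ have infinitesimal character $\nu$. Let $y>y'$ be consecutive letters of a block. In odd dimension we also allow $y$ to be the last letter of the orthogonal block and $y'=-y$. If no $\pm\nu_j$ lies in $(y',y)\cap(y+\frac12+\mathbb Z)$, then $b(\Pi,\pi)=0$.*

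*Proof.* Make the side of $\Pi$ the larger one. By Lemma 1 we may lower $y$ to $y'+1$, or to $\frac12$ in the last case.

Let $\Omega$ be the Casimir operator on $\Pi\otimes V$, normalized so that its possible eigenvalues are the $u_\mu$. By (F3), $-y$ is not an eigenvalue. Indeed, the corresponding summand is the translation of $\Pi$ to the wall of a simple root of $L$. When $y=\frac12$, it is instead the sum of $\Pi$ and its coherent continuation across such a wall. In both cases it is zero.

Suppose $B(\Pi,\pi)\ne0$. By (2), $\sum_k u^{-k-1}\Phi(\Omega^k)=R(u)$ on this space. So every pole of $R$ is an eigenvalue of $\Omega$. But $R$ has a pole at $-y$, because $y-\frac12\ne\pm\nu_j$. This is a contradiction. ∎

## 6. Proof of Theorem A

**Proposition 8.** *Let $\Pi,\pi\in\mathcal A$ form a pair, in either order, and let $J$ be the standard module of $\pi$. Then $b(\Pi,J)\ne0$ if and only if (A) holds and every arc of $\Pi$ is supported.*

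This implies Theorem A. Let $I$ be the standard module of $\Pi$. By Lemma 5, $B(I,J)$ has dimension at most one. A nonzero element descends to $\Pi\times\pi$ exactly when it descends both to $\Pi\times J$ and to $I\times\pi$.

*Proof of Proposition 8.* By Lemma 5 we may assume that (A) holds and that $\Pi$ has an arc. We use induction on the total number of arcs.

### Step 1. Removing arcs of π that support nothing

Suppose that a maximal arc $E$ of $\pi$ is contained in no arc of $\Pi$. Stretch so that $E$ is the longest of all arcs, and write $J=E\rtimes J_1$. By (3) and (4), $b(\Pi,J)\ne0$ if and only if $b(\Pi,J_1)\ne0$. Removing $E$ does not change which arcs of $\Pi$ are supported, so induction applies. We may therefore assume:

**(R1)** Every arc of $\pi$ is contained in an arc of $\Pi$.

Suppose $\pi$ has real arcs. Let $E$ and $D$ be the largest real arcs of $\pi$ and $\Pi$, with letters $c<a$. Suppose that no letter of $\Pi$ lies in $(c,a)$ and that $E\not\prec D$. Stretch so that $E$ is longer than all arcs except $D$.

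We claim that $E$ is not resonant with $\Pi$. Otherwise $(E\,\mathrm x^d|\mathrm x|^{1/2})^{-1}$ occurs in the Jacquet module of $\Pi$. By (F1), $c+d+\frac12$ is a letter of $\Pi$ that is at most $t(\Pi)=a$. So it equals $a$. By (F2), $E\,\mathrm x^d|\mathrm x|^{1/2}=D$, contradicting $E\not\prec D$.

So $E$ can be removed as before, and we may assume:

**(R2)** If no letter of $\Pi$ separates the letters of the largest real arcs $E$ of $\pi$ and $D$ of $\Pi$, then $E\prec D$.

Now fix any maximal arc $D$ of $\Pi$. By (R1), no arc of $\pi$ contains $D$, and every arc of $\pi$ that meets $D$ lies inside $D$. Stretch so that $D$ is the longest of all arcs. With $\Pi_1$ as in (F2), we have an exact sequence
$$0\to N\to M=D\rtimes\Pi_1\to\Pi\to0 .$$
By (3), (4) and induction, $b(M,J)\ne0$ exactly when all arcs of $\Pi$ other than $D$ are supported. Assume that they are. Then $b(\Pi_1,J)=b(M,J)=1$. It remains to prove that $b(\Pi,J)\ne0$ if and only if $D$ is supported.

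### Step 2. If D is not supported, the multiplicity is zero

Suppose first that $D$ contains no other arc of $\Pi$. Choose a letter $y$ of $D$ at which support fails. If a letter of $\pi$ lay between $y$ and $y^*$, the maximal object of $\pi$ containing it would also have a letter there. That object would be $\prec D$, by (R1) and (R2). So there is no such letter, and Lemma 7 gives $b(\Pi,J)=0$.

Suppose next that $D'$ is the next arc of $\Pi$ inside $D$. If an arc of $\pi$ contained $D'$, the maximal such arc $E$ would satisfy $D'\prec E\prec D$, by (R1), (R2) and (1). So no arc of $\pi$ contains $D'$.

Stretch so that $D'$ is longer than all arcs except $D$. The long intertwining operator factors through that of $D\times D'$. Hence $\Pi$ is a quotient of some $\tau\rtimes\Pi_2$, where $\tau$ is the Langlands quotient of $D\times D'$. By (F1), $\tau$ is not resonant with $J$. By (F4), $\operatorname{Wh}(\tau)=0$. Proposition 2 gives $b(\Pi,J)=0$.

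### Step 3. If D is supported, the form descends

Let $\ell$ be a nonzero invariant form on $M\times J$, and suppose that it does not vanish on $N$. Choose a minimal submodule $N_1\subset N$ on which it is nonzero, and a maximal proper submodule $N_2\subset N_1$. Then $\ell$ induces a nonzero form $\ell_Y$ on $Y\times J$, where $Y=N_1/N_2$.

This situation is preserved by stretching and by adding spectators, because $\ell$ vanishes on $N_i$ exactly when $b(M/N_i,J)\ne0$. By (F2) and (F3), $Y$ agrees with $\Pi$ outside the block of $D$, and no arc of $Y$ has the interval of $D$.

**Claim.** *There is a maximal arc $E$ of $\pi$ such that $E\prec D$ and no arc of $Y$ or of $\Pi_1$ contains $E$.*

Suppose that $D$ contains a next arc $D'$. Take the maximal arc $E$ of $\pi$ containing $D'$. It exists because $D$ is supported, and $E\prec D$ by (R1) and (R2). An arc of $Y$ or $\Pi_1$ containing $E$ would have the interval of $D$. So the claim holds in this case.

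Otherwise the block of $D$ has real rank one. By (F3), some letter $y$ of $D$ is then a compact letter of $Y$. This is impossible for a block $SO(1,1)$, so $D$ is supported in the second sense of the definition. Thus some letter $c$ of $\pi$ lies between $y$ and $y^*$.

If $c$ is compact, compare the numbers of compact letters of $\Pi$ and of $Y$ above $c$ in this block.

* If $y$ is the upper end of $D$, they are $0$ and $1$.
* If $y$ is the lower end of a block with $n$ letters, the first is $n-2$ and the second is $n-1$ or $n-3$.

In both cases the position of $c$ in the merged list of compact letters changes parity, while its charge does not change. So (A) fails for $(Y,\pi)$. Lemma 5 gives $b(Y,J)=0$, contradicting $\ell_Y\ne0$.

Hence $c$ belongs to an arc. Let $E$ be the maximal arc of $\pi$ containing $c$. Then $E\prec D$, by (R1) and (R2). An arc of $Y$ or $\Pi_1$ containing $E$ would have $y$ as a letter, and there is no such arc. The claim is proved.

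**Lengthening E.** Stretch so that $E$ is longer than all arcs of $Y$ and $\Pi_1$ and all other arcs of $\pi$. Write $J=E\rtimes J_1$. Since $E\prec D$, a finite sequence of lengthenings takes $E$ to
$$E^+=\begin{cases}D|\det|^{-1/2}&\text{if $D$ and $E$ are of the same kind,}\\ D|\mathrm x|^{-1/2}\times\operatorname{sgn}D|\mathrm x|^{-1/2}&\text{if $D$ is real and $E$ is complex.}\end{cases}$$
Put $J^+=E^+\rtimes J_1$, and write it as $D|\det|^{-1/2}\rtimes J_2$. We show that
$$b(\Pi,J^+)\ne0.\tag{5}$$

Since $b(\Pi_1,J)\ne0$ and $e(E)\ge t(\Pi_1)$, inequality (4) gives $b(\Pi_1,J_1)\ne0$. Hence $b(\Pi_1,J_2)\ne0$, by (3) if $J_2\ne J_1$. Add spectators so that the side of $\Pi_1$ is the larger one, and choose $0\ne\beta\in B(\Pi_1,J_2)$.

Realize $D^\vee\rtimes\Pi_1$ using an isotropic subspace contained in $W$, whose stabilizer in $G'$ is $P'$. Restriction to $G'$ sends its elements to sections induced from $D^\vee|\det|^{1/2}\boxtimes\Pi_1$. Pairing $D^\vee$ with $D$ and using $\beta$, we obtain an invariant form
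$$(f,h)\longmapsto\int_{P'\backslash G'}\langle f(g),h(g)\rangle_\beta\,dg\qquad\text{on }(D^\vee\rtimes\Pi_1)\times J^+ .$$
Evaluation at the identity maps the submodule $\Pi$ onto a dense subspace of the irreducible representation $D^\vee\boxtimes\Pi_1$. Taking $h$ supported near the identity coset shows that the form is nonzero on $\Pi$. This proves (5).

**Conclusion.** By Lemma 5, $b(M,J^+)\le1$. Together with (5), this shows that every invariant form on $M\times J^+$ vanishes on $N$.

Now make the side of $J$ the larger one, and let $\gamma:J^+\to J$ be the composite of the lengthening maps. Then $\gamma^*\ell$ vanishes on $N$, so $\gamma^*\ell_Y=0$. But $e(E)\ge t(Y)$, so neither $E$ nor any of its successive lengthenings is resonant with $Y$. Lemma 4 gives $\ell_Y=0$, a contradiction.

So $\ell$ vanishes on $N$, and $b(\Pi,J)\ne0$. ∎

## 7. Consequences

### Proof of Theorem B

Under either hypothesis, at most one letter of the other side lies between consecutive letters of a noncompact block. Below the last letter of a noncompact orthogonal block there is at most one letter if the dimension is odd, and none if it is even.

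Assume (A) and (S). Let $D$ be maximal among the arcs of both sides, and consider its block. Between any two consecutive letters of the block there is exactly one letter of the other side:

* between two compact letters, it is compact, by (A);
* between the ends of two arcs, it belongs to an arc nested between them, by (S);
* next to an end of the innermost arc, it belongs to an object inside that arc, by (S).

An odd-dimensional orthogonal block also has a letter of the other side below it. If the block has no compact letters, this follows from (S). Otherwise, consider the line fixed by the compact Cartan subgroup of the discrete series, and give it a charge as for letters. The identity $\operatorname{sig}V-\operatorname{sig}W=1$ says that this charge continues the alternation in (A). It equals the charge of the block's last compact letter. So a compact letter of the other side lies below that letter.

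It follows that the objects of the other side meeting $D$ lie inside $D$, and that they are the objects of one block of size one less. Their compact letters have a common sign, by (A). This pairs up two factors.

Each compact letter outside all arcs gives a pair consisting of a $U(1)$ and a $U(0)$. If there are no real arcs, the orthogonal factors have dimensions $0$ and $1$. A representation is determined by its objects, so we obtain presentations of $\Pi$ and $\pi$ satisfying (b), (c) and the first part of (a).

Each pair of unitary factors has an odd number of compact letters. By (A), the charges in the $i$-th pair therefore add up to $(-1)^{i-1}$. This sum is $(p_i-q_i)-(p_i'-q_i')$, which proves (a).

Conversely, assume (a)–(c). In each pair of factors, the smaller space is a hyperplane in the larger. So their arcs nest alternately. Their compact letters come next, alternate between the two sides, and have a common sign. For real arcs, the relation $\prec$ propagates from (c) by (1). This gives (S), and the signs in (a) give (A). ∎

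### Proof of Theorem C

All compact letters have sign $+$, so (i) is (A). By Lemma 5, as in §6, it suffices to assume (i) and show that $b(\Pi,J)\ne0$ is equivalent to (ii).

If $\Pi$ is its own standard module, this is Lemma 5. Otherwise $\chi\rtimes\sigma$ is reducible. Its infinitesimal character is then regular and integral [KS, Theorem 14.15 and Chapter 15], so $\Pi\in\mathcal A$. If $\pi\in\mathcal A$, apply Proposition 8.

If $\pi\notin\mathcal A$, then $t$ is either not in $s+\frac12+\mathbb Z$ or equal to some $w_j$. So (ii) says that some $w_j$ lies in $(s^*,s)$. This condition is necessary by Lemma 7. If it holds, then $b(\Pi,\sigma')\ne0$ by Proposition 8, and $b(\Pi,J)\ne0$ by (3). ∎

### The Kobayashi–Speh conjecture

Let $F,F'$ be irreducible finite-dimensional representations of $O(n+1,1)$ and $O(n,1)$ with $\operatorname{Hom}_{O(n,1)}(F,F')\ne0$. Let $\Pi_i(F)$ and $\pi_j(F')$ be their standard sequences. Conjecture 13.15 of [KS] asserts that
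$$\operatorname{Hom}_{O(n,1)}\big(\Pi_i(F),\pi_j(F')\big)\ne0\iff j\in\{i-1,i\}.$$

Here the letters interlace. On the special orthogonal groups, $\Pi_i(F)$ has one real arc, with letter $\lambda_{i+1}$, and $\pi_j(F')$ has one, with letter $\nu_{j+1}$. Discrete series have none. So (A) holds exactly when $j\in\{i-1,i\}$. In that case the two arcs are related by $\prec$, by [KS, Theorems 13.7, 13.9, 13.11], and (S) holds. Theorem A gives the assertion for the special orthogonal groups.

If no letter is $0$, the representation of the even-dimensional orthogonal group is isomorphic to its twist by $\det$. The assertion for the full groups is then equivalent to the one just proved.

If a letter is $0$, we can move both infinitesimal characters to the trivial ones without moving that letter. The isomorphisms of Lemma 1 and Lemma 3(1) used for this are equivariant for the full orthogonal groups, and translation preserves standard sequences. The assertion then follows from [KS, Theorems 4.1, 4.2]. ∎
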